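\documentclass[11pt,leqno]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cC}{\mathcal C}
\newcommand{\fM}{\mathfrak M}
\newcommand{\sh}{\mathsf h}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Fix}{\mathrm{Fix}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{question}[theorem]{Question}
\newtheorem{theo}{Theorem}
\renewcommand{\thetheo}{\Alph{theo}}
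\newtheorem{coro}[theo]{Corollary}

\begin{document}
\title{Analytic weak mixing on every manifold with a circle action}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that every compact connected real-analytic manifold of dimension at least two with a nontrivial analytic volume-preserving circle action carries a weakly mixing analytic diffeomorphism. The periodic points of this map are the fixed points of the action. Apart from the volume, all its ergodic measures are carried by the boundary and the non-free orbits. In particular, if the manifold is closed and the action is free, the map is minimal and uniquely ergodic. This answers a question of Fayad and Katok (2004). The main new tool enlarges, by a conjugacy, the complex domain of any map close to a generic rotation.
\end{abstract}

\tableofcontents

\section{Statement of the main theorems}

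Anosov and Katok \cite{AK70} proved that a compact connected manifold of dimension at least two with a nontrivial circle action carries smooth volume-preserving diffeomorphisms which are weakly mixing. These maps are limits of conjugates of rotations, and the conjugacies are built from cut-off functions. Analytic substitutes for the conjugacies tend to have complex singularities, which approach the real manifold as the construction goes on. This difficulty had been overcome only on a few manifolds with a very symmetric complexification.

We prove the analytic statement for every manifold and every action, see Theorem~\ref{main}. The proof rests on a realization result, Theorem~\ref{realization}, in which the conjugacies are not required to extend to a fixed complex domain. Only the conjugated maps are.

\subsection{Weakly mixing analytic diffeomorphisms}

\begin{question}[after Fayad--Katok {\cite[\S 7.1]{FK04}}]
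On which manifolds with a circle action can the approximation by conjugacy method produce real-analytic examples?
\end{question}

Analytic constructions were first made on tori, see \cite{FS05,BK19}, and on odd-dimensional spheres, where Fayad and Katok \cite{FK14} obtained unique ergodicity and Farr\'e \cite{Fa23} weak mixing. Berger \cite{Be22} then built an ergodic analytic symplectomorphism of the cylinder without periodic points, thereby disproving a conjecture of Birkhoff. By deforming the complex structure, he also obtained transitive pseudo-rotations of the disk and the sphere \cite{Be24}. Delaporte made these ergodic \cite{De25}, and then obtained exactly three ergodic measures on each of the three surfaces \cite{De26}. The case of an arbitrary manifold is recorded as open in \cite{BK19}, and to our knowledge it has remained so.

Throughout, $M$ is a compact connected real-analytic manifold of dimension $n\ge2$. It may have a boundary and need not be orientable. It carries a probability measure $\mu$ with positive analytic density and an effective analytic action $(R_t)_{t\in\T}$ of $\T=\R/\Z$ preserving $\mu$. (Any nontrivial action becomes effective after dividing by its kernel.) Let $\Fix$ be the fixed set of the action and put:
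\[\Sigma:=\partial M\cup\{x\in M: R_t(x)=x\text{ for some }t\neq0\}\;.\]
This is a closed set of measure zero.

\begin{theo}\label{main}
For every $\alpha$ in a residual subset of $\T$, there is an analytic diffeomorphism $f$ of $M$ preserving $\mu$ such that:
\begin{enumerate}[(1)]
\item $f$ is weakly mixing for $\mu$;
\item every ergodic invariant probability measure of $f$ other than $\mu$ is carried by $\Sigma$;
\item the set of periodic points of $f$ is $\Fix$.
\end{enumerate}
Moreover, $f$ is a limit of analytic volume-preserving conjugates of $R_\alpha$, and it can be chosen arbitrarily close to $R_\alpha$. Both assertions hold for the uniform distance on a complex neighborhood of $M$ which depends only on $(M,\mu,R)$.
\end{theo}

For free actions we obtain the analytic version of a theorem of Fathi and Herman \cite{FH77}:

\begin{coro}\label{free}
If $M$ is closed and the action is free, then $M$ carries an analytic volume-preserving diffeomorphism which is minimal, uniquely ergodic and weakly mixing.
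\end{coro}

This covers every analytic principal circle bundle over a closed connected manifold, for instance the unit tangent bundle of a closed oriented hyperbolic surface. In dimension two we get:

\begin{coro}\label{surfaces}
The compact cylinder, the closed disk and the sphere carry weakly mixing analytic symplectomorphisms with exactly three ergodic measures and, respectively, $0$, $1$ and $2$ periodic points.
\end{coro}

Corollary~\ref{surfaces} adds weak mixing to the examples of \cite{Be22,De26}. It could presumably also be reached with the principles of \cite{Be24,De26}, so the essential novelty of Theorem~\ref{main} lies in dimension $n\ge3$.

Our maps are not claimed to be entire, and the condition on $\alpha$ is a Liouville condition which we do not make explicit. Also, they leave $\Sigma$ invariant, whereas the smooth theorem of \cite{FH77} allows finite stabilizers. Hence we leave open:

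\begin{question}
Does Corollary~\ref{free} hold for actions which are only locally free?
\end{question}

\subsection{Main realization theorem and sketch of proof}\label{setting}

\paragraph{Complexification.} If $\partial M\ne\emptyset$, we double $M$, using an invariant analytic collar in which $\mu$ is a product. If necessary, we then pass to the orientation cover. This gives $M=\hat M/\Gamma_0$, where $\hat M$ is closed, connected and oriented, and $\Gamma_0\subset(\Z/2)^2$. The action lifts to $\hat M$ and commutes with $\Gamma_0$. The measure $\mu$ lifts to an analytic volume form $\omega$, which $\Gamma_0$ preserves up to sign.

Finitely many eigenspaces of an invariant analytic Laplacian embed $\hat M$ equivariantly in an orthogonal representation $\R^D$ of $\T\times\Gamma_0$. Let $\sigma$ be the complex conjugation of $\C^D$. Let $m$ be twice a positive common multiple of the nonzero weights of $\T$ on $\C^D$. Put:
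\[\Gamma_1:=\langle R_{1/m}\rangle\times\Gamma_0,\qquad \Gamma:=\Gamma_1\times\langle\sigma\rangle,\qquad G:=\T\times\Gamma_0\times\langle\sigma\rangle\;.\]
If $R_t\gamma x=x$ with $\gamma\in\Gamma_0\times\langle\sigma\rangle$, then $R_{2t}x=x$, so either $mt=0$ or $x$ is fixed by $\T$. Therefore:
\begin{equation}\label{stab}
\text{a point of $\C^D$ with nontrivial stabilizer in $G$ has nontrivial stabilizer in $\Gamma$.}
\end{equation}
Likewise, the preimage $\hat\Sigma\subset\hat M$ of $\Sigma$ is the set where $\Gamma_1$ does not act freely. Moreover $R_{1/m}$ has the same fixed points as the action. Let $\cD$ be the group of analytic diffeomorphisms of $\hat M$ which preserve $\omega$ and commute with $\Gamma_1$. Each element of $\cD$ induces an analytic diffeomorphism of $M$, denoted by the same letter, which preserves $\mu$, $\Sigma$ and $\Fix$.

We now fix a $G$-invariant Stein complexification $\Omega$ of $\hat M$ on which $\omega$ extends to a holomorphic volume form.

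If $n\ge3$, let $X\subset\C^D$ be a small invariant complexification of $\hat M$ and let $\rho(x):=|\Im x|^2$. We can assume that $\rho:X\to[0,r_0)$ is proper and has no critical point off $\hat M$, and that $\omega$ does not vanish on $X$. We put $\Omega:=\{\rho<r\}$, for a small $r$ fixed in \S\ref{sec:thin}.

If $n=2$, we use analytic action-angle coordinates $(\theta,y)$; near a fixed point one first linearizes the action. They identify $\hat M$ with $\T^2$ or with the sphere $\{x_1^2+x_2^2+y^2=1\}$, with the standard rotations, and $\omega$ with a multiple of $d\theta\wedge dy$. The elements of $\Gamma_0$ have the form $(\theta,y)\mapsto(\theta+a(y),\pm y+b)$ with $a$ analytic. We let $\Omega$ be the subset of $(\C/\Z)^2$, resp.\ of the complex quadric, where $y$ lies in a thin annulus around $\T$, resp.\ in a thin symmetric rectangle around $[-1,1]$.

A holomorphic map is \emph{admissible} if it preserves $\omega$ and commutes with $\Gamma$. A \emph{neighborhood of $R_\alpha$ on $\Omega$} is the set of all admissible maps which are defined near a given invariant compact set $K\subset\Omega$ and are $\epsilon$-close to $R_\alpha$ on $K$, for a given $\epsilon>0$. We always take $K$ to be a neighborhood of $\hat M$ and $\epsilon$ small, so that these maps restrict to elements of $\cD$.

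\paragraph{Moves.} By the principal orbit theorem, $B:=(M\setminus\Sigma)/\T$ is a connected manifold, of dimension $d:=n-1$. Let $F_\R$ be the sphere of dimension $n-2$ if $n\ge3$, and a point if $n=2$. A \emph{shell} is a smooth $\T$-equivariant map
\[S:(\theta,u,\xi)\in\T\times[0,1]\times F_\R\longrightarrow\hat M\setminus\hat\Sigma\]
which induces an embedding of $[0,1]\times F_\R$ in $B$, and such that $S^*\omega=d\theta\wedge du\wedge\omega_F$ for a volume form $\omega_F$ on $F_\R$. The last condition can always be achieved by reparametrizing each segment $[0,1]\times\{\xi\}$, and this preserves analyticity. The shell is \emph{analytic} if $S$ is analytic; for $n=2$ we require in addition that $S$ be affine in the coordinates $(\theta,y)$.

A \emph{move} is a pair $(S,\sh)$, where $S$ is a shell and $\sh$ is a compactly supported Hamiltonian diffeomorphism of $(0,1)^2$. For $q\in m\N$ it defines a smooth diffeomorphism $h_q$ of the shell. On each cell $(\frac iq,\frac{i+1}q)\times(0,1)\times\{\xi\}$, the map $h_q$ is $\sh$ read in the coordinates $(q\theta-i,u)$. We extend $h_q$ to $\hat M$ by $\Gamma_0$-equivariance and by the identity.

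\begin{theorem}[Main realization result]\label{realization}
Let $(S,\sh)$ be a move with analytic shell. The following holds for every $\alpha$ in a residual subset of $\T$. Given a neighborhood $\cV$ of $R_\alpha$ on $\Omega$ and $\epsilon>0$, there are arbitrarily large $q\in m\N$ and neighborhoods $\cV'$ of $R_\alpha$ on $\Omega$ such that, for every $g\in\cV'$, some $H\in\cD$ satisfies:
\[d_{C^1}(H\circ h_q^{-1},\id)<\epsilon\quad\text{and}\quad H\circ g\circ H^{-1}\text{ extends to an element of }\cV\;.\]
\end{theorem}

Since the same domain $\Omega$ occurs on both sides, the theorem can be iterated. This is how Theorem~\ref{main} is obtained in \S\ref{sec:main}.

\begin{proof}[Sketch of proof]
Let $k$ be a local biholomorphism commuting with $R_{1/q}$, and let $\alpha$ be very close to $p/q$. The pull-back of $R_\alpha$ by $k$ is then close to $R_\alpha$, however large $k$ is. We cannot pull back a perturbation $g$ of $R_\alpha$ in the same way, because $k$ leaves the domain of $g$. However, $g$ is conjugate to $R_\alpha$ on regions where the circles of the action are cut open. So it is enough that $k$ take its values in the domain of $g$ near a set which cuts all these circles. We use $g$ there and $R_\alpha$ elsewhere, and we glue the two maps by solving a $\bar\partial$-equation.

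We apply this surgery in two ways. First, $k$ is an explicit map which folds the cuts back into the domain of $g$. This shows that the domain of $g$ can be enlarged by a conjugacy, away from the real locus and the non-free orbits. Hence we may assume that the complex domain is as thin as we like near a given shell. Second, $k$ is an entire approximation of $h_q^{-1}$ in the coordinates of the shell. It is close to the identity near the two ends of the shell, where the result is glued to $g$.
\end{proof}

Cutting along a fundamental domain and uniformizing is the idea behind the inverse renormalization of Yoccoz \cite{Yo95} and P\'erez-Marco \cite{PM93} in one complex variable; see \cite{BGH25} for a related smooth construction. Deformations of the complex structure were introduced in the present context by Berger \cite{Be24}. Our entire approximation refines \cite[Thm 1.8]{Be22}, which builds on \cite{BT24}. The gluing lemma is an equivariant volume-preserving variant of the splitting lemma of Forstneri\v c \cite{Fo03}, and domains are enlarged by Grauert's method of convex bumps, see \cite{Fo17}.

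\section{Proof of the main theorems}\label{sec:main}

\subsection{Notations for averages}\label{sec:averages}

Let $\bar B:=M/\T$ and let $\nu$ be the image of $\mu$ on $\bar B$. We identify functions on $\bar B$ with invariant functions on $M$. For a function $\phi$ on $M$ and $j\in\Z$, put:
\[\Pi_j\phi:=\int_\T e^{-2\pi ijt}\,\phi\circ R_t\,dt\quad\text{and}\quad\|\phi\|_*:=\sup_j\|\Pi_j\phi\|_{L^2}\le\|\phi\|_{L^2}\;.\]
For $\phi$ real and continuous, put:
\[\phi^0:=\phi-\int\phi\,d\mu\quad\text{and}\quad\beta(\phi):=\min\Big(\int\phi\,d\mu,\ \inf_\Sigma\phi\Big)\;.\]

Let $(S,\sh)$ be a move and let $Y$ be the second coordinate of $\sh$. The \emph{operator of the move} acts on $\psi\in C^0(\bar B)$ by
\[A\psi(u,\xi):=\int_0^1\psi(Y(s,u),\xi)\,ds\]
in the shell, and by $A\psi=\psi$ elsewhere. It is positive, fixes the constants and preserves $\nu$. Hence it does not increase the uniform and $L^2$ norms, and $\beta(A\psi)=\beta(\psi)$. As $h_q$ changes $\theta$ by at most $1/q$, Riemann sums give, for every $\phi\in C^0(M)$:
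\begin{equation}\label{riemann}
\Pi_0(\phi\circ h_q)\longrightarrow A\,\Pi_0\phi\quad\text{uniformly as }q\to\infty\;.
\end{equation}

Choose countably many analytic shells whose induced embeddings in $B$ are $C^1$-dense among those of all shells. This is possible: approximate $S|\{\theta=0\}$ by an analytic map, extend it equivariantly and reparametrize the segments. We take this family stable under the substitutions $\theta\mapsto\theta+Lu$, $L\in\Z$. Choose also a countable $C^0$-dense set of maps $\sh$. Let $\fM$ be the resulting countable set of moves. The next two lemmas are proved in \S\ref{sec:smooth}.

\begin{lemma}\label{averaging}
For every real $\psi\in C^0(\bar B)$ and $\delta>0$, some finite product $A$ of operators of moves in $\fM$ satisfies $A\psi>\beta(\psi)-\delta$.
\end{lemma}

\begin{lemma}\label{mixing}
Consider finitely many $\phi\in C^0(M)$ with $\|\Pi_0\phi\|_{L^2}<\delta$. There is a move in $\fM$ such that $\|\phi\circ h_q\|_*<2\delta$ for each of them and for all large $q$.
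\end{lemma}

\subsection{Proof of Theorem~\ref{main}}

Fix an irrational $\alpha$ for which Theorem~\ref{realization} holds for all the moves in $\fM$. Such $\alpha$ form a residual set.

\begin{claim}\label{step}
Let $\cV$ be a neighborhood of $R_\alpha$ on $\Omega$, let $\cC\subset C^0(M,\R)$ be compact and let $\epsilon>0$. There are a neighborhood $\cV'$ of $R_\alpha$ on $\Omega$, a $C^1$-bounded set $\cH\subset\cD$ and $T\ge1$ with the following property. For every $g\in\cV'$ there is $H\in\cH$ such that $f:=HgH^{-1}$ extends to an element of $\cV$ and satisfies, for all $\phi\in\cC$:
\begin{enumerate}[$(P_1)$]
\item $\displaystyle\frac1T\sum_{0\le i<T}\phi\circ f^i\ge\beta(\phi)-\epsilon$ on $M$;
\item $\displaystyle\frac1{T^2}\sum_{0\le i,j<T}\Big|\int\phi^0\circ f^i\cdot\phi^0\circ f^j\,d\mu\Big|^2\le\epsilon$.
\end{enumerate}
\end{claim}

\begin{proof}[Proof that Claim~\ref{step} implies Theorem~\ref{main}]
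Let $(\phi_i)_{i\ge1}$ be dense in $C^0(M,\R)$ and let $\cV_0$ be any neighborhood of $R_\alpha$, defined by a compact set $K$. For $s\ge1$, apply the claim to $\cV_{s-1}$, to $\epsilon=1/s$ and to the closure of
\[\{\phi_i\circ H_1\circ\dots\circ H_{s-1}: i\le s,\ H_j\in\cH_j\},\]
which is compact by Ascoli's theorem. This gives $\cV_s$, $\cH_s$ and $T_s$. We shrink $\cV_s$ so that, for some $c_s>0$, all its elements $g$ satisfy on $\hat M$:
\begin{equation}\label{noper}
\mathrm{dist}(g^i(x),x)\ge c_s\,\mathrm{dist}(x,\Fix)\quad\text{for }1\le i\le s\;.
\end{equation}
Here $\Fix$ is the fixed set in $\hat M$, and $\mathrm{dist}(x,\emptyset):=1$. This is possible because $g$ preserves the submanifold $\Fix$ and is $C^1$-close to $R_\alpha$, while $1$ is not an eigenvalue of $DR_{i\alpha}$ on the normal bundle of $\Fix$.

For every $l$, start from $R_\alpha\in\cV_l$ and conjugate it successively into $\cV_{l-1},\dots,\cV_0$ as in the claim. We obtain a map $f_l\in\cV_0$ which is conjugate to $R_\alpha$ in $\cD$. Let $s\le l$. The elements of $\cD$ preserve $\mu$ and $\beta$, so $f_l$ satisfies $(P_1)$ and $(P_2)$ for $\phi_1,\dots,\phi_s$, with $T=T_s$ and $\epsilon=1/s$. The elements of $\cH_j$ preserve the volume, so they are uniformly bi-Lipschitz. Hence $f_l$ also satisfies \eqref{noper}, with a constant independent of $l$.

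By Montel's theorem, a subsequence of $(f_l)$ converges locally uniformly in the interior of $K$ to a holomorphic map $f$. It restricts to an element of $\cD$ and satisfies all the above inequalities. It is the identity on $\Fix$, as each $f_l$ is. A periodic point in $M$ lifts to a periodic point in $\hat M$, so \eqref{noper} gives (3).

By $(P_1)$, every invariant probability measure $\lambda$ of $f$ satisfies $\int\phi\,d\lambda\ge\beta(\phi)$ for all continuous $\phi$. By the Hahn--Banach theorem, $\lambda$ is a convex combination of $\mu$ and a probability measure on $\Sigma$. As $\Sigma$ is invariant and $\mu(\Sigma)=0$, this gives (2).

The left side of $(P_2)$ is the squared $L^2$ norm of the Birkhoff average of $\phi^0\otimes\phi^0$ under $f\times f$. If $e$ is an eigenfunction of $f$ of norm one, then $e\otimes\bar e$ is invariant, so this quantity is at least $|\langle\phi^0,e\rangle|^4$. Thus $e$ is orthogonal to every $\phi_i^0$, and so it is constant. This gives (1).
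\end{proof}

\begin{proof}[Proof of Claim~\ref{step}]
The terms of $(P_1)$ and $(P_2)$ are continuous in $\phi$, uniformly in $f$ and $T$. So we may assume that $\cC$ is finite. Let $\delta>0$ be small compared with $\epsilon$.

Call a smooth diffeomorphism $h$ \emph{reachable} if there are a neighborhood $\cV'$ and a $C^1$-bounded set $\cH\subset\cD$ such that each $g\in\cV'$ is conjugated into $\cV$ by an element of $\cH$, and
\[\sup_{H\in\cH,\ \phi\in\cC}\|\phi\circ H-\phi\circ h\|_{C^0}<\delta\;.\]
The identity is reachable. Suppose that $h$ is reachable and take a move in $\fM$. We have:
\[\|\phi\circ H\circ H'-\phi\circ h\circ h_q\|_{C^0}\le\|\phi\circ H-\phi\circ h\|_{C^0}+\|\phi\circ h\circ(H'\circ h_q^{-1})-\phi\circ h\|_{C^0}\;.\]
So Theorem~\ref{realization}, applied to $\cV'$, shows that $h\circ h_q$ is reachable for arbitrarily large $q$.

Next, there is a product $A$ of operators of moves in $\fM$ such that, for all $\phi\in\cC$:
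\begin{equation}\label{two}
A\,\Pi_0\phi>\beta(\phi)-\delta\quad\text{and}\quad\|A\,\Pi_0\phi^0\|_{L^2}<\delta\;.
\end{equation}
Indeed, each inequality persists when further operators are applied, so we can arrange them one at a time. The first is Lemma~\ref{averaging}. For the second, approximate the current function in $L^2$ by a continuous function $\psi$ of mean zero which vanishes on $\Sigma$. Applying Lemma~\ref{averaging} to $\psi$, and then to the negative of the result, makes $\psi$ uniformly small.

By \eqref{riemann}, we can follow the factors of $A$ and get a reachable $h$ for which \eqref{two} holds with $\Pi_0(\phi\circ h)$ and $\Pi_0(\phi^0\circ h)$ in place of $A\Pi_0\phi$ and $A\Pi_0\phi^0$. One more move, given by Lemma~\ref{mixing}, yields a reachable $h$ such that:
\[\Pi_0(\phi\circ h)>\beta(\phi)-\delta\quad\text{and}\quad\|\phi^0\circ h\|_*<2\delta\;.\]
Consider the left sides of $(P_1)$ and $(P_2)$ for the pair $(R_\alpha,\phi\circ h)$. As $T\to\infty$, the first converges uniformly to $\Pi_0(\phi\circ h)$. The second converges to
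\[\sum_j\|\Pi_j(\phi^0\circ h)\|_{L^2}^4\le4\delta^2\|\phi^0\|^2_{L^2}\;.\]
Fix $T$ large, and then shrink $\cV'$. Replacing $(R_\alpha,\phi\circ h)$ by $(g,\phi\circ H)$ changes both quantities by $O(\delta)$. After the change of variable $H$, they become those of $(HgH^{-1},\phi)$.
\end{proof}

\subsection{Proof of the corollaries}

\begin{proof}[Proof of Corollary~\ref{free}]
Here $\Sigma=\emptyset$, so $\mu$ is the only invariant probability measure of $f$. It has full support, so $f$ is minimal.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{surfaces}]
For the standard action, $\Sigma$ has two components, each a point or a circle. Both are invariant, as $f$ is close to $R_\alpha$. A circle homeomorphism without periodic points is uniquely ergodic. So each component carries exactly one invariant probability measure.
\end{proof}

\section{Realization and extension theorems}

\subsection{The four ingredients}\label{sec:ingredients}

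The $n$-dimensional complex manifolds below carry a holomorphic volume form $\omega$ and a finite group of \emph{symmetries}. These are holomorphic or antiholomorphic diffeomorphisms which send $\omega$ to $\pm\omega$ or $\pm\bar\omega$. On $\Omega$ the group is $\Gamma$. Admissible maps and neighborhoods of $R_\alpha$ are defined as in \S\ref{setting}. Note that a smooth map which preserves $\omega$ is holomorphic, because the kernel of $\omega$ is the bundle of $(0,1)$-vectors.

We write ``$g_j\to g$ on $U$'' if every compact subset of $U$ lies in the domain of $g_j$ for large $j$, and $g_j\to g$ there with all derivatives. Identities between such sequences are meant on each compact subset, for large $j$. By a diagonal argument, it suffices to construct such sequences on an arbitrary compact subset. A property holds for \emph{generic} $\alpha$ if it holds on a residual set. For any numbers $\kappa_q>0$:
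\begin{equation}\label{generic}
\text{for generic $\alpha$, we have $0<\mathrm{dist}(\alpha,\tfrac1q\Z)<\kappa_q$ for infinitely many $q\in m\N$.}
\end{equation}

Let $\phi$ preserve $\omega$ and be close to the identity. Its \emph{flux} through an $(n-1)$-cycle $c$ is the integral of $\omega$ over the short homotopy from $c$ to $\phi(c)$. It depends only on the homology class of $c$. Homology is taken with real coefficients.

\begin{lemma}[Splitting]\label{splitting}
Let $N=N_1\cup N_2$ be a Stein manifold covered by two open sets invariant under the symmetries. Let $\phi_j\to\id$ be admissible on $N_1\cap N_2$. Assume that for each $(n-1)$-cycle $c$ of $N_1\cap N_2$ which bounds both in $N_1$ and in $N_2$, the flux of $\phi_j$ through $c$ is zero for large $j$. Then there are admissible maps $a_j\to\id$ on $N_1$ and $b_j\to\id$ on $N_2$ such that $a_j=b_j\circ\phi_j$ on $N_1\cap N_2$.
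\end{lemma}

The flux condition is automatic if $H_n(N)=0$, or if $N_1\cap N_2\to N_2$ is a homotopy equivalence. In both cases $c$ bounds in $N_1\cap N_2$.

A \emph{flat model} is a manifold
\[E=\C/\Z\times\C^\ell\times F\ni(\theta,y,\xi),\qquad\omega=d\theta\wedge dy_1\wedge\dots\wedge dy_\ell\wedge\omega_F,\]
where $\ell\ge1$ and $F$ is a Stein manifold, possibly a point. The circle acts by translation of $\theta$. The symmetries are generated either by $R_{1/m}$ (the \emph{complex case}), or by $R_{1/m}$ and $\sigma(\theta,y,\xi)=(\bar\theta,\bar y,\bar\xi)$, for a real structure on $F$ (the \emph{real case}). As $F$ is Stein of dimension at most $n-2$, we have $H_n(\T\times F)=0$.

A \emph{slab} is a set $W=\{\Im\theta\in J\}\times P\times F$ invariant under the symmetries, where $J$ is an open interval and $P\subset\C^\ell$ is a contractible Stein domain. For $q\in m\N$, it has the covering:
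\[\tilde W:=\big(\tfrac1q\Z/\Z\big)\times\{\theta\in\C:\Im\theta\in J\}\times P\times F\longrightarrow W,\qquad(a,\theta,y,\xi)\mapsto(a+\theta,y,\xi)\;.\]
We lift $R_{1/q}$ to the translation of $a$, and $\sigma$ to the conjugation of $(\theta,y,\xi)$. Sets and maps are \emph{$q$-symmetric} if they are invariant, resp.\ equivariant, under $R_{1/q}$ and the symmetries.

\begin{lemma}[Surgery]\label{surgery}
Let $U\subset E$ be an invariant open set containing a slab $W$. Let $N\subset E$ be a Stein open set with $H_n(N)=0$, which is the union of two $q$-symmetric open sets $N_1$ and $N_2$. Let $k:N\to E$ be admissible and $q$-symmetric. Assume that:
\begin{enumerate}[(a)]
\item $k(N_1)\subset U$;
\item $k|N_1\cap N_2$ lifts to a continuous $q$-symmetric map $\tilde k:N_1\cap N_2\to\tilde W$.
\end{enumerate}
Let $K\subset N$ and $K_1\subset N_1$ be compact and let $\epsilon>0$. Then there is $\kappa>0$ such that the following holds whenever $0<\mathrm{dist}(\alpha,\frac1q\Z)<\kappa$. For every $g$ in some neighborhood of $R_\alpha$ on $U$, there are admissible maps $f$ and $k'$ such that $f$ is $\epsilon$-close to $R_\alpha$ on $K$, $k'$ is $\epsilon$-close to $k$ on $K_1$, and $k'\circ f=g\circ k'$ wherever both sides are defined.
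\end{lemma}

These two lemmas are proved in \S\ref{sec:complex}.

Let $U\subset U'$ be open sets invariant under the circle and the symmetries. We write $U\leadsto U'$ if the following holds for generic $\alpha$: for every admissible sequence $g_j\to R_\alpha$ on $U$, there are admissible sequences
\[f_j\to R_\alpha\text{ on }U'\quad\text{and}\quad c_j\to\id\text{ on }U\quad\text{such that}\quad c_j\circ g_j=f_j\circ c_j\;.\]
This relation is transitive. The next theorem is proved in \S\ref{sec:convex} and \S\ref{sec:thin}.

\begin{theorem}[Extension]\label{extension}
Every analytic shell extends to a holomorphic embedding in $\Omega$ of a box
\[Q=\{|\Im\theta|<a\}\times\{0<\Re u<1,\ |\Im u|<b\}\times F\]
whose $\Gamma_0$-translates are disjoint. Here $0<a\le\infty$, and $F$ is a Stein complexification of $F_\R$ which deformation retracts onto $F_\R$. Moreover, one can choose $Q$ and a $G$-invariant Stein open set $\Omega'$, with $\hat M\subset\Omega'\subset\Omega$, so that:
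\begin{enumerate}[(i)]
\item $Q\leadsto W_0:=\C/\Z\times\big(\C\setminus((-\infty,0]\cup[1,\infty))\big)\times F$ in the real flat model;
\item $\Omega'\leadsto\Omega$;
\item for every $\eta>0$, the set $\Omega'\cap Q\cap\{\eta\le\Re u\le1-\eta\}$ is closed in $\Omega'$.
\end{enumerate}
\end{theorem}

The slab $W_0$ misses two real rays. To compensate for this, our entire approximation must avoid the set:
\[L_q:=\{(\theta,u)\in\C/\Z\times\C:\ \Re\theta\in\tfrac1q\Z,\ u\in\R\setminus(0,1)\}\;.\]

\begin{proposition}[Approximation]\label{approx}
Let $h$ be a diffeomorphism of $\T\times\R$ generated by a Hamiltonian which is $1/q$-periodic in $\theta$ and compactly supported in $\T\times(3\eta,1-3\eta)$. Let $K\subset\C/\Z\times\{0<\Re u<1\}$ be compact. There is a real entire automorphism $k$ of $\C/\Z\times\C$, preserving $d\theta\wedge du$ and commuting with $R_{1/q}$, such that:
\begin{enumerate}[(a)]
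\item $k$ is arbitrarily $C^1$-close to $h$ on $\T\times[0,1]$;
\item $k$ is arbitrarily close to the identity on $K\cap\{\Re u\notin(\eta,1-\eta)\}$;
\item $k(K)\cap L_q=\emptyset$.
\end{enumerate}
\end{proposition}

Assertions (a) and (b) are essentially \cite[Thm 1.8]{Be22}. The new point is (c). The proof is in \S\ref{sec:approx}.

\subsection{Proof that these statements imply Theorem~\ref{realization}}

Take $Q$ and $\Omega'$ from Theorem~\ref{extension}. Choose $\eta>0$ such that the Hamiltonian of $\sh$ is supported in $(0,1)\times(3\eta,1-3\eta)$. Let $Q_\R$ be the real locus of $Q$ and put $Q_{\rm end}:=Q\cap\{\Re u\notin[\eta,1-\eta]\}$. Exhaust $Q$ by relatively compact boxes $Q_1\Subset Q_2\Subset\cdots$ of the same product form.

\medskip\noindent\emph{Surgery in the box.} For $j\ge1$ and $q\in m\N$, apply Proposition~\ref{approx} to $h_q^{-1}$ and to the projection of $\bar Q_{j+1}$. Let the resulting map $k$ act trivially on $F$. We take the approximation so accurate that:
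\begin{itemize}
\item $h_q\circ k$ is $1/j$-close to the identity in the $C^1$ topology on $Q_\R$;
\item $k$ is $1/j$-close to the identity on $Q_j\cap Q_{\rm end}$;
\item $k$ sends into $Q$ a compact neighborhood $K_1\subset Q_{j+1}$ of $\bar Q_j\cap(\bar Q_{\rm end}\cup Q_\R)$.
\end{itemize}
Put:
\[N:=Q_{j+1},\qquad N_1:=N\cap k^{-1}(W_0),\qquad N_2:=N\cap k^{-1}\{\Re\theta\notin\tfrac1q\Z\}\;.\]
Assertion (c) of the proposition gives $N=N_1\cup N_2$. On $N_1\cap N_2$, the map $k$ lifts to the part of $\tilde W_0$ where $0<\Re\theta<1/q$. So Lemma~\ref{surgery} applies with $U=W=W_0$ and $K=\bar Q_j$. We apply it with a precision which is small in terms of $j$, $q$ and $k$, and obtain a number $\kappa_{j,q}>0$.

Let $\alpha$ be generic, so that (i), (ii) and \eqref{generic} hold, the last for each sequence $(\kappa_{j,q})_q$. For each $j$, choose $q_j\ge j$ with $0<\mathrm{dist}(\alpha,\frac1{q_j}\Z)<\kappa_{j,q_j}$. If $g$ is close enough to $R_\alpha$ on $\Omega$, we can first extend $g|Q$ to a large compact subset of $W_0$ by (i), and then perform the surgery. The conjugacy given by (i) is as close to the identity as we like near $k(K_1)$, and we absorb it into $k'$.

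We thus obtain neighborhoods $\cV_j$ of $R_\alpha$ on $\Omega$ with the following property. For every choice of $g_j\in\cV_j$ we have $g_j\to R_\alpha$ on $\Omega$, and there are admissible maps $f_j$ and $k_j$ such that:
\begin{gather*}
f_j\to R_\alpha\text{ on }Q,\qquad k_j\to\id\text{ on }Q_{\rm end},\qquad h_{q_j}\circ k_j\to\id\text{ in }C^1_{\rm loc}(Q_\R),\\
k_j\circ f_j=g_j\circ k_j\quad\text{on }Q_{\rm end}\cup Q_\R\;.
\end{gather*}
We transport these maps to the $\Gamma_0$-translates of $Q$.

\medskip\noindent\emph{Gluing to the rest of the manifold.} By (iii), $\Omega'$ is covered by the open sets
\[\Omega_1:=\Omega'\setminus\Gamma_0(Q\setminus Q_{\rm end})\quad\text{and}\quad\Omega_2:=\Omega'\cap\Gamma_0Q\;.\]
Their intersection lies in $\Gamma_0Q_{\rm end}$, where $\phi_j:=k_j^{-1}\to\id$.

Let $\Delta:=\T\times[\eta/2,1-\eta/2]\times F_\R$. An $(n-1)$-cycle of $Q_{\rm end}$ which bounds in $Q$ is homologous in $Q_{\rm end}$ to a multiple of $\partial\Delta$. The map $k_j^{-1}$ is defined on all of $\Delta$ and preserves $\omega$. As $H_n(Q)=0$, its flux through $\partial\Delta$ is $\int_{k_j^{-1}\Delta}\omega-\int_\Delta\omega=0$. So Lemma~\ref{splitting} gives $a_j\to\id$ on $\Omega_1$ and $b_j\to\id$ on $\Omega_2$ with $a_j=b_jk_j^{-1}$.

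The maps $a_jg_ja_j^{-1}$ on $\Omega_1$ and $b_jf_jb_j^{-1}$ on $\Omega_2$ agree on the intersection. They define an admissible sequence $f'_j\to R_\alpha$ on $\Omega'$. On $\hat M$, the maps $a_j$ and $b_jk_j^{-1}$ define an analytic map $H'_j$ with $H'_j\circ h_{q_j}^{-1}\to\id$ in the $C^1$ topology. Hence $H'_j\in\cD$ and $f'_j=H_j'g_jH_j'^{-1}$ on $\hat M$. Finally, (ii) gives $c_j\to\id$ on $\Omega'$ which conjugates $f'_j$ to a sequence converging to $R_\alpha$ on $\Omega$.

So $H_j:=c_j\circ H'_j$ satisfies both conclusions of the theorem for large $j$. This holds for every choice of the sequence $g_j\in\cV_j$. Therefore $q=q_j$ and $\cV'=\cV_j$ are suitable for all large $j$.\qed

\subsection{Extension from convex sets}\label{sec:convex}

An invariant subset of $\C/\Z\times\C^\ell$ is called \emph{convex} if it is convex in the variables $(\Im\theta,y)$.

\begin{lemma}\label{convex}
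If $C$ is a nonempty convex open set, then $C\times F\leadsto E$ in the complex case.
\end{lemma}

\begin{proof}
Our explicit maps act trivially on $F$, so we drop this factor from the notation.

\medskip\noindent\emph{Step 1.} Let $C'$ be a bounded convex open set which meets $\{\Im\theta=0\}$, and let $C=C'\cap\{\Im\theta<0\}$. We show that $C\leadsto C'$.

Let $K\subset C'$ and $K_1\subset C$ be compact. Take a convex open set $N\Subset C'$ which contains them and meets $\{\Im\theta=0\}$. There are convex open sets $P_0\Subset P\subset\C^\ell$ and $\delta>0$ such that:
\[\bar N\cap\{|\Im\theta|\le3\delta\}\subset\{y\in P_0\},\qquad W:=\{-3\delta<\Im\theta<0\}\times P\subset C,\qquad K_1\subset\{\Im\theta<-2\delta\}\;.\]
After translating $y$ we have $0\in P_0$. Take $b>\sup_N\Im\theta$. Take $\Lambda>0$ such that the closed ball of radius $e^{-\Lambda}\sup_N|y|$ around $0$ lies in $P_0$. Put $\tau:=\frac12\delta e^{-\ell\Lambda}$.

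Define a continuous path $\psi_0:[-\delta,b]\to\C$ as follows. During $[-\delta,-\delta+\tau]$ it runs along the segment from $0$ to $\Lambda$, and then along the segment from $\Lambda$ to $\Lambda-\frac{i\pi}{2\ell}$. Afterwards it is constant. Put:
\[\gamma(s):=-i\delta+i\int_{-\delta}^se^{\ell\psi_0}\;.\]
The derivative of $\gamma$ is real after time $-\delta+\tau$, so $-\delta\le\Im\gamma\le-\delta/2$. If $(is,y)\in\bar N$ and $s\ge-\delta$, then $e^{-\psi_0(s)}y\in P_0$. This follows from convexity on the first segment, and from the choice of $\Lambda$ afterwards. Thus:
\begin{equation}\label{fold}
\big(\gamma(s),e^{-\psi_0(s)}y\big)\text{ stays in a compact subset of }W\;.
\end{equation}

Let $q\in m\N$ and consider the comb:
\[Z:=\{\Im\theta\le-\delta\}\cup\{\Re\theta\in\tfrac1q\Z,\ \Im\theta\le b\}\;.\]
In the variable $\zeta=e^{-2\pi iq\theta}$, it is a punctured disk with a radial segment attached. By Mergelyan's theorem, there is a polynomial $\psi$ in $\zeta$, without constant term, which is arbitrarily close to $0$ on the disk and to $\psi_0(\Im\theta)$ on the segment. Put:
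\[\Theta(\theta):=\theta+\int_{-i\infty}^\theta(e^{\ell\psi}-1)\quad\text{and}\quad k(\theta,y):=\big(\Theta(\theta),e^{-\psi(\theta)}y\big)\;.\]
The map $k$ is entire, has Jacobian $1$ and commutes with $R_{1/q}$. By the Schwarz lemma, it is close to the identity on $\bar N\cap\{\Im\theta\le-\delta\}$. On $\bar N\cap\{\Re\theta=0,\ \Im\theta\ge-\delta\}$ it is close to the map \eqref{fold}. Therefore the open set
\[N_1:=N\cap\Big(k^{-1}(W)\cup\big(k^{-1}(C)\cap\{\Im\theta<-2\delta\}\big)\Big)\]
contains $N\cap\{\theta\in Z\}$. Together with
\[N_2:=N\cap\{\Im\theta>-2\delta,\ \Re\theta\notin\tfrac1q\Z\},\]
it covers $N$. We have $k(N_1)\subset C$ and $k(N_1\cap N_2)\subset W$. A lift is given by $\tilde k(a+\theta,y):=(a,\Theta(\theta),e^{-\psi(\theta)}y)$, for $a\in\frac1q\Z/\Z$ and $0<\Re\theta<1/q$.

We can thus apply Lemma~\ref{surgery} with $U=C$, for every $q$, and then \eqref{generic}. As $k$ is close to the identity on $K_1$, the inverse of $k'$ is the required conjugacy. Countably many choices of $K$, $K_1$ and of the precision suffice, so $C\leadsto C'$.

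\medskip\noindent\emph{Step 2.} Let $C$ be arbitrary. Every compact subset of $C$ lies in a nonempty bounded open polytope $C_0\subset C$. After a perturbation, each inequality defining $C_0$ involves $\Im\theta$. It then reads $\pm\Im(\theta+\lambda(y))<0$, with $\lambda$ complex affine.

Let $C'\supset C_0$ be any bounded convex open set. We go from $C'$ to $C_0$ by imposing these inequalities one at a time. Each stage is either trivial or given by Step 1 in the coordinates $(\pm(\theta+\lambda(y)),y)$, where $\alpha$ becomes $\pm\alpha$. Hence $C_0\leadsto C'$. We conclude by exhausting $C$ and $E$.
\end{proof}

\begin{lemma}\label{attach}
Let $U\subset U'$ be invariant open sets in $\Omega$ or in a real flat model, with $U'$ Stein. Let $\gamma$ range over $\Gamma_0\times\langle\sigma\rangle$, resp.\ over $\langle\sigma\rangle$. Assume that $U'=U\cup\bigcup_\gamma\gamma O$, where the open sets $\gamma O$ are pairwise disjoint. Assume also that a $\T$-equivariant volume-preserving chart identifies $O$ with $C'\times F$ and $O\cap U$ with $C\times F$, where $C\subset C'$ are nonempty convex open sets. Then $U\leadsto U'$.
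\end{lemma}

\begin{proof}
Let $g_j\to R_\alpha$ on $U$. Lemma~\ref{convex} gives $f_j\to R_\alpha$ on $O$ and $\phi_j\to\id$ on $O\cap U$ with $\phi_jg_j=f_j\phi_j$. Transport them to each $\gamma O$. Apply Lemma~\ref{splitting} with $N_1=U$ and $N_2=\bigcup\gamma O$; the inclusion of $N_1\cap N_2$ in $N_2$ is a homotopy equivalence. The maps $a_jg_ja_j^{-1}$ and $b_jf_jb_j^{-1}$ then glue to a sequence converging to $R_\alpha$ on $U'$.
\end{proof}

\subsection{Proof of Theorem~\ref{extension}}\label{sec:thin}

Assertion (i) holds for every box, by two applications of Lemma~\ref{attach}. First attach $O=\{\Im\theta>0,\ 0<\Re u<1,\ |\Im u|<b\}$ and its mirror image; this replaces $a$ by $\infty$. Then attach $O=\{\Im u>0\}$ and its mirror image; this gives $W_0$.

If $n=2$, the shell is affine. We take $\Omega'=\Omega$ and let $Q$ be the whole part of $\Omega$ where $0<\Re u<1$. Then (ii) and (iii) are obvious. From now on $n\ge3$.

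\medskip\noindent\emph{A function vanishing on the non-free orbits of $G$.} Let $p_0=1$ and let $p_1,\dots,p_s$ be real generators of the algebra of $\Gamma_1$-invariant polynomials on $\C^D$. With the complex bilinear extension of the scalar product, put:
\[\delta(x):=\prod_{\gamma\in\Gamma_1\setminus\{1\}}\langle x-\gamma x,x-\gamma x\rangle\quad\text{and}\quad\psi:=\int_\T\sum_{i=0}^s|\Im(\delta p_i)|^2\circ R_t\,dt\;.\]
The function $\psi\ge0$ is real-analytic, plurisubharmonic and $G$-invariant.

If $x$ is fixed by some $\gamma\in\Gamma_1\setminus\{1\}$, then $\delta(x)=0$. If $x$ is fixed by $\gamma\sigma$ with $\gamma\in\Gamma_1$, then every $\delta p_i$ is real at $x$. By \eqref{stab}, $\psi$ vanishes wherever $G$ does not act freely, and in particular on $\hat M$.

Conversely, if $\psi(x)=0$ and $\delta(x)\neq0$, then every $p_i(x)$ is real, so $\bar x\in\Gamma_1x$. Near $\hat M\setminus\hat\Sigma$ we have $\delta\ne0$, and there $\bar x\in\Gamma_1x$ forces $\bar x=x$. Thus:
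\begin{equation}\label{zero}
\text{near $\hat M\setminus\hat\Sigma$, the zero set of $\psi|X$ is $\hat M$.}
\end{equation}

Consider the semianalytic subset of $X$ where $\psi>0$ and $d\rho$ is a negative multiple of $d\psi$. Its closure does not meet $\hat M$; the argument is that of \cite[\S3]{Mi68}. Otherwise the curve selection lemma would give an analytic arc in this set issuing from $\hat M$. Both $\rho$ and $\psi$ would have positive derivative along an initial part of the arc, which is absurd. We fix $r$ so that this set does not meet $\{\rho\le r\}$. This choice does not depend on the shell.

\medskip\noindent\emph{The domain $\Omega'$.} Let $\chi$ be a smooth convex function on $\R$ which vanishes on $(-\infty,1]$ and has $\chi(2)=1$. For $\lambda>0$ put:
\[\Phi_\lambda:=\rho/r+\chi(\psi/\lambda)\quad\text{and}\quad D_\lambda:=\{\Phi_\lambda<1\}\subset\Omega\cap\{\psi<2\lambda\}\;.\]
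The function $\Phi_\lambda$ is strictly plurisubharmonic. By the choice of $r$, it has no critical point on $\{\Phi_\lambda=1\}$. The sets $D_\lambda$ are invariant Stein neighborhoods of $\hat M$. They increase with $\lambda$ and equal $\Omega$ for large $\lambda$.

If $a$, $b$ and $F$ are small, the shell extends to an embedding of $\bar Q$ in $\Omega$ with disjoint $\Gamma_0$-translates. By \eqref{zero}, we can assume that $\psi>0$ on the compact part of $\partial Q$ where $|\Im\theta|=a$, or $|\Im u|=b$, or $\xi\in\partial F$. For small $\lambda$, the set $\Omega':=D_\lambda$ avoids this part. This gives (iii).

By compactness and transitivity, (ii) follows if every $\lambda>0$ has a neighborhood in which $D_{\lambda'}\leadsto D_{\lambda''}$ whenever $\lambda'<\lambda''$. Fix $\lambda$. The group $G$ acts freely on the compact set $Z:=\partial D_\lambda\cap\{\psi\ge\lambda/2\}$.

\medskip\noindent\emph{Convex charts.} The $\T$-orbit of a point of $Z$ has an equivariant holomorphic chart $(\theta,y)\in\C/\Z\times\C^d$, obtained by flowing a transversal, in which the orbit is $\T\times\{0\}$. After changing $y$, we have $\omega=d\theta\wedge dy$. With $s=\Im\theta$, write:
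\[\Phi_\lambda-1=c_1s+\Re l(y)+c_2s^2+s\Re l'(y)+\Re A(y)+\mathcal L(y)+O(3),\]
where $l,l'$ are complex linear, $A$ is complex quadratic and $\mathcal L$ is Hermitian. In every such chart, strict plurisubharmonicity gives $c_2>0$ and $\mathcal L>0$. We can make the Hessian positive definite on the tangent hyperplane of $\partial D_\lambda$, in the variables $(s,y)$, as follows.

If $c_1\neq0$, we add a linear function of $y$ to $\theta$ to get $l=0$. We then replace $\theta$ by $\theta+iA(y)/c_1$ to get $A=0$. The Hessian on $\{s=0\}$ is now given by $\mathcal L$.

If $c_1=0$, then $l\neq0$. As $d\ge2$, a linear change of determinant one gives $l=y_1$. We add a linear function of $y$ to $\theta$ to get $l'=0$. We then replace $y_1$ by $y_1+A(y)$. Finally, by integrating in $y_2$, we replace $y_2$ by a function $y_2+O(2)$ which restores $\omega=d\theta\wedge dy$. The quadratic part is now $c_2s^2+\mathcal L(y)$.

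In both cases, for a large constant $C$, the function $e^{C\Phi_\lambda}$ is strictly convex on the closure of a small convex neighborhood $O$ of the orbit. So $O\cap\{\Phi<1\}$ is nonempty and convex for every invariant $\Phi$ which is $C^2$-close to $\Phi_\lambda$. We take $O$ so small that its images under $\Gamma_0\times\langle\sigma\rangle$ are disjoint.

\medskip\noindent\emph{Bumps.} Cover $Z$ by finitely many such sets $\Gamma O_1,\dots,\Gamma O_I$. Take smooth $G$-invariant functions $\chi_i\ge0$, compactly supported in $\Gamma O_i$, whose sum is at most $1$ and equals $1$ near $Z$. For $\lambda'<\lambda''$ close to $\lambda$, put:
\[\Phi^i:=\Phi_{\lambda'}+(\chi_1+\dots+\chi_i)(\Phi_{\lambda''}-\Phi_{\lambda'})\quad\text{and}\quad U_i:=\{\Phi^i<1\}\subset\Omega\;.\]
The functions $\Phi^i$ are $C^2$-close to $\Phi_\lambda$ on $\bar\Omega$, so the increasing sets $U_i$ are Stein. We have $U_0=D_{\lambda'}$. Also $U_I=D_{\lambda''}$, because $D_{\lambda''}\setminus D_{\lambda'}$ lies in a small neighborhood of $Z$. Lemma~\ref{attach}, with $O=O_i\cap U_i$, gives $U_{i-1}\leadsto U_i$. This proves (ii).\qed

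\subsection{Proof of Proposition~\ref{approx}}\label{sec:approx}

As in \cite{Be22,BT24}, we use horizontal twists and small vertical shears. To obtain (c), we choose the shears real and small along the whole of the unbounded lines $\{\Re\theta\in\frac1q\Z\}$.

Let $K\subset\{|\Im\theta|<a\}$. A \emph{good shear} is a map
\[V(\theta,u)=(\theta,u+v(\theta))\quad\text{with}\quad v(\theta)=w(\cos2\pi q\theta),\]
where $w$ is real entire, $|w|<\eta$ on $\R$, and $|v|<\eta$ on $\{|\Im\theta|\le a\}$. A \emph{twist} is a map $T_\tau(\theta,u)=(\theta+\tau(u),u)$ with $\tau\in C_c^\infty((3\eta,1-3\eta))$. Let $\mathcal G$ be the $C^\infty$-closure of the group generated by the maps $VT_\tau V^{-1}$. They are all supported in $\T\times[2\eta,1-2\eta]$.

\medskip\noindent\emph{The map $h$ belongs to $\mathcal G$.} Let $\mathfrak g$ be the set of vector fields whose flow lies in $\mathcal G$. By the Trotter product formula, it is a closed vector space. It is invariant under $\mathcal G$.

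Let $w$ be real entire and bounded on $\R$. The shear given by $sw$ is good for small $s$. So $\mathfrak g$ contains the Hamiltonian field of $\mathcal T(u-sv(\theta))$, where $\mathcal T'=\tau$. Differentiating at $s=0$, we see that it contains the field of $v(\theta)\tau(u)$.

These functions $w$ are dense in $C^\infty([-1,1])$, so $\mathfrak g$ contains the field of $\cos(2\pi qj\theta)\tau(u)$ for all $j\ge0$. Conjugating by a twist which is a rigid rotation over the support of $\tau$, we can add any phase to the cosine. By Fourier expansion, $\mathfrak g$ contains the field of every $1/q$-periodic Hamiltonian compactly supported in $\T\times(3\eta,1-3\eta)$. Approximating the Hamiltonian of $h$ by one which is piecewise constant in time, we get $h\in\mathcal G$.

\medskip\noindent\emph{Entire approximation.} Fix a finite composition of factors $VT_\tau V^{-1}$ which is close to $h$. For each factor, apply Mergelyan's theorem to $\tau'$ on the union of $[0,1]$ and two large rectangles, symmetrize and integrate. This gives real polynomials $\tau_j$ such that $\tau_j\to\tau$ in $C^1_{\rm loc}(\R)$, and $\tau_j\to0$ uniformly on the compact subsets of
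\[P:=\{u\in\C:\Re u\notin(\tfrac52\eta,1-\tfrac52\eta)\}\;.\]
The entire automorphisms $VT_{\tau_j}V^{-1}$ converge to the factor in $C^1_{\rm loc}(\T\times\R)$. Since $|v|<\eta$ on $\{|\Im\theta|\le a\}$, they converge to the identity on a fixed neighborhood of $K\cap\{\Re u\notin(\eta,1-\eta)\}$. So (a) and (b) hold as soon as $j$ is large enough in each factor.

For (c), let $K'$ be a compact set disjoint from $L_q$. We claim that $VT_{\tau_j}V^{-1}(K')$ is disjoint from $L_q$ for large $j$. Otherwise, along a subsequence, there are points $x_j\in V^{-1}(K')$, converging to some $x$, such that $T_{\tau_j}(x_j)\in V^{-1}(L_q)$. The function $\cos2\pi q\theta$ is real on $\{\Re\theta\in\frac1q\Z\}$, so the coordinate $u$ takes its values in $P$ on $V^{-1}(L_q)$. As $T_{\tau_j}$ preserves $u$, we get $\tau_j(u(x_j))\to0$. Hence $x\in V^{-1}(K'\cap L_q)$, a contradiction.

The set $K$ is disjoint from $L_q$. We choose the indices $j$ one factor after another, in the order in which the factors are applied to $K$. This gives (c).\qed

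\section{Complex analytic lemmas}\label{sec:complex}

We use three classical facts about a Stein manifold $N$; see \cite{Fo17}, and \cite[Th.~4.1]{Dem82} for the second.
\begin{enumerate}[(S1)]
\item There are a proper holomorphic embedding $e$ of $N$ in a complex vector space and a holomorphic retraction $\pi$ of a neighborhood of the image onto $N$. Both can be taken equivariant for a linear or antilinear action of the symmetries. Indeed, one uses all the maps $e\circ\gamma$, conjugated when $\gamma$ is antiholomorphic, and one averages the projection onto the tangent bundle.
\item Let $\rho$ be smooth and strictly plurisubharmonic, and use the metric $i\partial\bar\partial\rho$. Every $\bar\partial$-closed $(n,1)$-form $w$ with $\int|w|^2e^{-\rho}<\infty$ equals $\bar\partial v$ for some $v$ with $\int|v|^2e^{-\rho}\le\int|w|^2e^{-\rho}$.
\item A holomorphic $n$-form with vanishing periods has a holomorphic primitive. By the open mapping theorem, a sequence of such forms tending to $0$ has primitives tending to $0$.
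\end{enumerate}
By (S1), we can interpolate equivariantly between the identity and a map $\phi$ close to it. We use the formula $\pi((1-\chi)e+\chi\, e\circ\phi)$, where $\chi$ is an invariant function with values in $[0,1]$.

\subsection{Straightening a volume form}

\begin{lemma}\label{straighten}
Let $N$ be Stein and let $\omega_j\to\omega$ on $N$ be smooth complex $n$-forms which transform like $\omega$ under the symmetries. Assume that each $\omega_j$ is locally the pull-back of $\omega$ by a diffeomorphism. Assume also that for each $n$-cycle $Z$, we have $\int_Z\omega_j=\int_Z\omega$ for large $j$. Then there are smooth equivariant maps $\psi_j\to\id$ on $N$ such that $\psi_j^*\omega=\omega_j$.
\end{lemma}

\begin{proof}
Let $\rho$ be an invariant strictly plurisubharmonic exhaustion. Let $D=\{\rho<c\}$, for a large regular value $c$. The form $\omega_j$ defines an integrable complex structure $J_j$ for which it is holomorphic, and $J_j$ converges to the given structure. For large $j$, the function $\rho$ is uniformly strictly $J_j$-plurisubharmonic near $\bar D$. So $(D,J_j)$ is Stein.

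We have $\bar\partial_{J_j}e\to0$ on $\bar D$ with all derivatives. Apply (S2) to $\bar\partial_{J_j}e\wedge\omega_j$. We get maps $v_j$ with $\bar\partial_{J_j}v_j=\bar\partial_{J_j}e$ and $v_j\to0$ in $L^2(D)$. By interior elliptic estimates, $v_j\to0$ on $D$ with all derivatives. Average $e-v_j$ over the symmetries and compose with $\pi$. This gives equivariant holomorphic maps $\chi_j$ from $(D,J_j)$ to $N$, with $\chi_j\to\id$ on $D$.

The forms $\omega'_j:=(\chi_j^{-1})^*\omega_j$ are holomorphic on $\{\rho<c-1\}$ and converge to $\omega$. As $H_n(D)$ is finite-dimensional, they have the same periods as $\omega$ for large $j$. By (S3) and averaging, $\omega_j'=\omega+d\beta_j$, where $\beta_j\to0$ is holomorphic and transforms like $\omega$.

Following Moser, define holomorphic equivariant vector fields $Y_s$, $0\le s\le1$, by $\iota_{Y_s}(\omega+s\,d\beta_j)=-\beta_j$. Their time-one maps $\Phi_j$ tend to the identity on $\{\rho<c-1\}$ and satisfy $\Phi_j^*\omega'_j=\omega$. We put $\psi_j:=\Phi_j^{-1}\circ\chi_j$. As $c$ is arbitrarily large, this proves the lemma.
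\end{proof}

\begin{proof}[Proof of Lemma~\ref{splitting}]
Take an invariant smooth function $\chi$ which equals $0$ near $N\setminus N_2$ and $1$ near $N\setminus N_1$. Interpolating between $\id$ and $\phi_j$ with $\chi$, we get smooth equivariant maps $\tilde a_j\to\id$ on $N_1$. The maps $\tilde b_j:=\tilde a_j\phi_j^{-1}$ extend by the identity to a sequence $\tilde b_j\to\id$ on $N_2$. The forms $(\tilde a_j^{-1})^*\omega$ and $(\tilde b_j^{-1})^*\omega$ agree on $N_1\cap N_2$. They define forms $\omega_j\to\omega$ on $N$.

Write an $n$-cycle as $Z=Z_1+Z_2$, with $Z_i$ a chain in $N_i$. Put $c:=\partial Z_1$, and let $\Pi_j$ be the short homotopy with $\partial\Pi_j=c-\phi_j(c)$. The cycle $Z$ is homologous to $\tilde a_j(Z_1)+\tilde b_j(Z_2+\Pi_j)$, so:
\[\int_Z\omega_j=\int_Z\omega+\int_{\Pi_j}\omega=\int_Z\omega\;.\]
Let $\psi_j$ be given by Lemma~\ref{straighten}. The maps $a_j:=\psi_j\tilde a_j$ and $b_j:=\psi_j\tilde b_j$ are equivariant and preserve $\omega$. Hence they are admissible, and $a_j=b_j\phi_j$.
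\end{proof}

\subsection{Lemma for the surgery}

Let $W$ be a slab and let $\alpha=p/q+t$ with $t\ne0$. Lift $R_\alpha$ to $\tilde W$ by:
\[\tilde R(a,\theta,y,\xi):=(a+p/q,\theta+t,y,\xi)\;.\]
Let $g_j\to R_\alpha$ be admissible on $W$. It has admissible lifts $\tilde g_j\to\tilde R$ on $\tilde W$. The next lemma provides Fatou coordinates for them.

\begin{lemma}\label{fatou}
There are admissible maps $\phi_j\to\id$ on $\tilde W$ such that $\phi_j\circ\tilde g_j=\tilde R\circ\phi_j$.
\end{lemma}

\begin{proof}
Assume $t>0$; the other case is symmetric. By interpolation, take smooth equivariant maps $\chi_j\to\id$ on $\{-t/3<\Re\theta<4t/3\}$ which equal $\id$ where $\Re\theta<t/3$, and $\tilde g_j\tilde R^{-1}$ where $\Re\theta>2t/3$. They satisfy $\chi_j\tilde R=\tilde g_j\chi_j$ on $\{|\Re\theta|<t/3\}$. Extend them by this relation. Each compact set requires a bounded number of iterates, so $\chi_j\to\id$ on $\tilde W$.

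The forms $\chi_j^*\omega$ are $\tilde R$-invariant. The map $\tilde R$ acts freely and properly, and commutes with the symmetries. The quotient $\tilde W/\tilde R$ is a finite union of products of a plane annulus, possibly infinite, with $P\times F$. So it is Stein and its $n$-th homology vanishes. Apply Lemma~\ref{straighten} to it and lift the result. We get equivariant maps $\psi_j\to\id$ on $\tilde W$ which commute with $\tilde R$ and satisfy $\psi_j^*\omega=\chi_j^*\omega$. We put $\phi_j:=\psi_j\circ\chi_j^{-1}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{surgery}]
Choose $q$-symmetric open sets $N'_i\Subset N_i$ with $K_1\subset N'_1$ and $K\subset N'_1\cup N'_2$. The map $k$ is a local biholomorphism. So $Y:=k^*\partial_\theta$ is a holomorphic vector field on $N$, which is $q$-symmetric and preserves $\omega$. For $\alpha=p/q+t$, put:
\[f_0:=R_{p/q}\circ\exp(tY)\;.\]
Choose $\kappa$ so small that, for $|t|<\kappa$, the flow up to time $t$ keeps $\bar N_i'$ in $N_i$, and $f_0$ is $\epsilon/2$-close to $R_\alpha$ on $K$. Then $kf_0=R_\alpha k$, and $\tilde kf_0=\tilde R\tilde k$ near $\bar N'_1\cap\bar N_2'$. Fix such a $t\ne0$. It suffices to treat an arbitrary admissible sequence $g_j\to R_\alpha$ on $U$.

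If $u$ is close to the identity, let $k^*u$ be the map close to the identity such that $k\circ k^*u=u\circ k$. Define $\tilde k^*u$ similarly. With $\phi_j$ given by Lemma~\ref{fatou}, put:
\[\hat g_j:=f_0\circ k^*(R_{-\alpha}g_j)\ \text{ near }\bar N'_1\quad\text{and}\quad\hat\phi_j:=\tilde k^*\phi_j\ \text{ on }N_1\cap N_2\;.\]
These maps are well defined by (a) and (b), and they are admissible. We have $\hat g_j\to f_0$, $\hat\phi_j\to\id$ and $k\hat g_j=g_jk$. Near $\bar N'_1\cap\bar N'_2$ we have:
\[\tilde k\,\hat\phi_j\,\hat g_j=\phi_j\,\tilde g_j\,\tilde k=\tilde R\,\phi_j\,\tilde k=\tilde k\,f_0\,\hat\phi_j\;.\]
As $\tilde k$ is locally injective, $\hat\phi_j\hat g_j=f_0\hat\phi_j$ there.

Since $H_n(N)=0$, Lemma~\ref{splitting} gives $a_j=b_j\hat\phi_j$. The maps $a_j\hat g_ja_j^{-1}$ on $N'_1$ and $b_jf_0b_j^{-1}$ on $N'_2$ agree on the intersection. They define admissible maps $f_j\to f_0$. With $k'_j:=k\circ a_j^{-1}$ on $N'_1$, we have $k'_j\to k$ and $k'_jf_j=g_jk'_j$.
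\end{proof}

\section{Smooth lemmas}\label{sec:smooth}

\subsection{Lemma for the invariant measures}

A \emph{cube} is a smooth embedding of $[0,1]^d$ in $B$ which pulls back $\nu$ to a constant multiple of the Lebesgue measure. Any smooth embedding of $[0,1]^d$ becomes a cube after a triangular change of coordinates. We need two elementary facts.

First, let $K\subset B$ be compact and $\epsilon>0$. Then $K$ is covered by the interiors of $d+1$ cubes, each of measure greater than $1-\epsilon$. This is clear for $d=1$. For $d\ge2$, a triangulation covers $K$ by $d+1$ finite families of smooth closed balls, one family for each dimension of simplices, the balls of each family being disjoint. Add disjoint balls to each family until its measure exceeds $1-\epsilon$. As $B$ is connected, an ambient isotopy moves the whole family into a small coordinate cube. So the family lies in the interior of a cube.

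Second, given a cube and $1\le i\le d$, there is a shell whose segments $[0,1]\times\{\xi\}$ include all the segments of the cube parallel to the $i$-th axis, with their parametrization. This is trivial for $d=1$. For $d\ge2$, the set $\{1\le|x|\le2\}\subset\R^d$ contains a copy of $[0,1]^d$ made of radial segments. By the disk theorem, its identification with the given cube extends to an embedding of $\R^d$ in $B$, and this embedding lifts to $\hat M$. Reparametrizing the segments changes nothing in the cube, where the density is constant.

\begin{proof}[Proof of Lemma~\ref{averaging}]
We may assume that $\beta(\psi)=0$ and $\min\psi=-a<0$. Put $c:=2^{-d(d+1)-2}$. We will find a product $A$ with $A\psi\ge-(1-c)a$. As $\beta(A\psi)=0$, the lemma then follows by iteration.

The function $\varphi:=\psi+a$ is nonnegative and $\int\varphi\,d\nu\ge a$. Since $\varphi\ge a$ on $\Sigma$, the set $K:=\{\varphi\le a/2\}$ is compact in $B$. Choose $d+1$ cubes and $\epsilon>0$ such that the inner cubes $[\epsilon,1-\epsilon]^d$ cover $K$, and each has measure at least $1-a/(2\max\varphi)$.

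There is a compactly supported Hamiltonian diffeomorphism of $(0,1)^2$ which is the quarter turn $(s,u)\mapsto(1-u,s)$ on $[\epsilon,1-\epsilon]^2$, see \cite{FS05}. Rescale it to $(0,\frac12)\times(0,1)$ and extend it by the identity. We get a map $\sh$ whose second coordinate satisfies $Y(s,u)=u$ for $s\ge\frac12$, and $Y(s,u)=2s$ for $(2s,u)\in[\epsilon,1-\epsilon]^2$.

Fix one of the cubes, with inner cube $I$. Let $A_i$ be the operator of $\sh$ in the shell adapted to the $i$-th axis. For every continuous $\varphi'\ge0$, we have $A_i\varphi'\ge\varphi'/2$ everywhere, and $A_i\varphi'\ge\frac12\int_\epsilon^{1-\epsilon}\varphi'\,dx_i$ on $I$. Hence $A':=A_d\cdots A_1$ satisfies:
\[A'\varphi'\ge2^{-d}\varphi'\ \text{ on }\bar B\quad\text{and}\quad A'\varphi'\ge2^{-d}\int_I\varphi'\,d\nu\ \text{ on }I\;.\]
Apply to $\varphi$ the operators $A'$ of the $d+1$ cubes in turn. Each intermediate function has integral at least $a$ and is at most $\max\varphi$. So its integral over each inner cube is at least $a/2$. By the second inequality on $K$ and the first one off $K$, the final function is at least $2^{-d(d+1)}a/2=2ca$ everywhere.

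The operator of a move depends continuously, in the strong topology, on $\sh$ and on the embedding induced by the shell. Replacing our moves by nearby moves in $\fM$, we get $A\varphi\ge ca$.
\end{proof}

\subsection{Lemma for weak mixing}

\begin{proof}[Proof of Lemma~\ref{mixing}]
By the two facts above, $\fM$ contains shells whose image in $M$ has measure arbitrarily close to $1$. In such a shell, expand each $\phi$ in Fourier series in $(\theta,u)$ and drop the terms independent of $\theta$. We see that $\phi$ is $\frac32\delta$-close in $L^2(M)$ to a finite sum of functions
\[\varphi=c(\xi)\,e^{2\pi i(j\theta+lu)}\quad\text{with }j\neq0,\]
extended by zero outside the shell. After a substitution $\theta\mapsto\theta+Lu$ with $L$ large, all these terms also have $l\ne0$. Recall that $h_q$ preserves $\mu$, and that $\|\cdot\|_*$ is a seminorm bounded by the $L^2$ norm. So it suffices to choose $\sh$ such that $\|\varphi\circ h_q\|_*$ is as small as we like, for each term $\varphi$ and all large $q$.

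For $\Lambda>0$, the map $(s,u)\mapsto(s,u+\Lambda s^2\bmod1)$ preserves the area of the square. It is therefore a limit in measure of permutations of small squares. By \cite[Thm 4.1]{Be22}, any family of disjoint smooth closed disks can be sent onto another one with the same areas by a compactly supported symplectomorphism. In the open square such a map is Hamiltonian. So we can take $\sh$ in our countable set and arbitrarily close in measure to the above map.

Let $\{\cdot\}$ denote the fractional part. For large $q$, the function $\varphi\circ h_q$ is then close in $L^2$ to:
\[c(\xi)\,e^{2\pi i(j\theta+lu)}\,e^{2\pi il\Lambda\{q\theta\}^2}\;.\]
By van der Corput's lemma, the seminorm $\|\cdot\|_*$ of this function is at most:
\[\|\varphi\|_{L^2}\cdot\sup_{r\in\Z}\Big|\int_0^1e^{2\pi i(l\Lambda s^2-rs)}\,ds\Big|=O(\Lambda^{-1/2})\;.\]
We choose first $\Lambda$, then $\sh$, and finally $q$.
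\end{proof}

\end{document}
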